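\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Fcal{\mathcal{F}}
\def\Acal{\mathcal{A}}
\def\Ncal{\mathcal{N}}
\def\hau{\mathcal{H}}
\def\netm{\mathcal{M}}
\def\grint{\mathrm{G}}
\def\gauge{\mathfrak{D}}
\def\Id{\mathrm{Id}}
\def\dist{\mathrm{d}}
\def\dd{\mathrm{d}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\def\ph{\varphi}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lem}[prp]{Lemma}
\newtheorem{cor}[prp]{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Mass transference to Cantor sets]{Mass transference and large intersection properties on Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a mass transference principle from Lebesgue measure to Cantor sets. It applies to the points approximated by an arbitrary family of affine subspaces, and yields their Hausdorff measure and a large intersection property on almost every dilate of a homogeneous self-similar set, on almost every translate of a nonlinear Cantor set, and on products of such sets. We deduce the theorems of Jarn\'ik, Duffin--Schaeffer and Baker--Schmidt for Hausdorff measures on almost every dilate of the middle-third Cantor set, and similar results for the exceptional frequencies of KAM theory. The main tool is a sharp $L^q$ smoothing estimate for nonlinear Cantor measures.
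\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Many exceptional sets in number theory and in small divisor problems have the form
\begin{equation}\label{defF}
\Fcal=\left\{x\in\R^d \:\bigl|\: \dist(x,P_i)<r_i\text{ for infinitely many }i\right\},
\end{equation}
where the $P_i$ are affine subspaces of some dimension $k<d$. Their size in $\R^d$ is well understood. Suppose that $\Fcal$ acquires full Lebesgue measure when each $r_i$ is replaced by $g(r_i)^{1/(d-k)}$. Then the mass transference principle of V.~Beresnevich and S.~Velani~\cite{BV1,BV2}, completed in~\cite{AB}, shows that $\Fcal$ has maximal Hausdorff measure for the gauge $r^kg(r)$. Under similar assumptions, A.~Durand~\cite{D08,D09} showed that $\Fcal$ is a set with large intersection in the sense of K.~Falconer~\cite{F94}, so that its size survives countable intersections.

Much less is known about the trace of $\Fcal$ on a Cantor set, a question which goes back to K.~Mahler~\cite{Mah}. Let $\mathcal{C}$ be the middle-third Cantor set, of dimension $\kappa=\log2/\log3$. Y.~Bugeaud and Durand~\cite{BD} conjectured that the points of $\mathcal{C}$ with irrationality exponent at least $v\geq 2$ form a set of dimension
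\begin{equation}\label{BDconj}
\max\left\{\frac{2}{v}+\kappa-1,\ \frac{\kappa}{v}\right\}.
\end{equation}
The second term comes from the rationals lying in $\mathcal{C}$, to which mass transference inside $\mathcal{C}$ applies~\cite{LSV}. The first term says that codimensions add up. It comes from the approximating points that lie outside $\mathcal{C}$, and the usual principles do not produce it. Following the proof of Khintchine's theorem for self-similar measures~\cite{BHZ}, Y.~He and L.~Liao~\cite{HL1,HL2} obtained~(\ref{BDconj}) for $v$ close to two.

One expects codimensions to add up whenever the Cantor set is in general position. This is classical when the set is moved by the whole similarity group~\cite[Chapter~13]{Mat}, for then two points move independently. It is also known for several models of random approximating points~\cite{BD,HSSZ}. For the translates of $\mathcal{C}$, Bugeaud and Durand proved the expected upper bound almost surely. Lower bounds are more delicate, because a single parameter leaves no independence between two points. In fact, the expected lower bound fails for some sets~(\ref{defF}) and almost every translate of $\mathcal{C}$, see Remark~\ref{remfail}.

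We show that this obstruction disappears in the presence of nonlinearity, and that the Lebesgue theory of $\Fcal$ then governs its trace on the Cantor set. No arithmetic information is needed.

\begin{nota}
For $\alpha>0$, let $\gauge(\alpha)$ be the set of functions $h:(0,1]\to(0,\infty)$ such that, for some $\eta>0$, the function $h(r)/r^\eta$ is nondecreasing and $h(r)/r^{\alpha-\eta}$ is nonincreasing. Near zero, this covers all the gauges $r^s(\log 1/r)^a$ with $0<s<\alpha$. We write $\Id$ for the identity function, and $\R^d$ carries the supremum norm.
\end{nota}

Here is the simplest case of our main result, Theorem~\ref{main}. Let $d=1$, so that the $P_i$ are points $x_i$, and let $h\in\gauge(\kappa)$. \emph{If Lebesgue-almost every real $x$ satisfies $|x-x_i|<r_i^{1-\kappa}h(r_i)$ infinitely often, then for almost every $t>0$ the set $\Fcal\cap t\mathcal{C}$ has infinite Hausdorff $h$-measure. The same is true for any countable intersection of such sets $\Fcal$.} A covering argument provides the converse in the classical situations. Thus we obtain zero--infinity laws on almost every dilate of $\mathcal{C}$, at every exponent for which the expected dimension lies strictly between $0$ and $\kappa$. They cover approximation by rationals without monotonicity, by algebraic numbers of any degree and by $b$-adic rationals. The theorem also treats translates of nonlinear Cantor sets, such as those defined by continued fractions, and it extends the main result of~\cite{D09} on affine subspaces to products of Cantor sets. It says nothing about a prescribed value of $t$, and does not settle~(\ref{BDconj}).

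The proof rests on Theorem~\ref{smooth}: for $q$ close to one, convolution with a nonlinear Cantor measure of dimension $\kappa$ gains almost $\kappa(1-1/q)$ derivatives in $L^q$. This strengthens the polynomial Fourier decay of these measures~\cite{Kau,BDy}. Their convolutions with self-conformal or Ahlfors regular measures are studied in~\cite{HS,Pyo,ARW}. The other factor in our convolutions is very far from regular, as it lives on tiny, well separated balls.

Section~\ref{largeint} introduces the Cantor sets and the large intersection classes, and Section~\ref{approx} states the two theorems. Sections~\ref{dioph} and~\ref{dyn} contain the applications. The theorems are proved in Sections~\ref{proofmain} and~\ref{proofsmooth}.

\section{Cantor sets and large intersection properties}\label{largeint}

A \emph{Cantor system} is a finite family $(\gamma_a)_{a\in\Sigma}$ of at least two $C^2$ maps from a compact interval $I$ into itself, with disjoint images and with $0<|\gamma_a'|<1$. For a word $w=a_1\ldots a_n$, put $\gamma_w=\gamma_{a_1}\circ\dots\circ\gamma_{a_n}$, $I_w=\gamma_w(I)$ and $s_w=|I_w|/|I|$. We use the standard bounded distortion estimates~\cite[Chapters~4 and~5]{F97}:
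\[
|\gamma_w'|\asymp s_w,\qquad |\gamma_w''|\lesssim s_w,\qquad s_{vw}\asymp s_vs_w,
\]
and the children $I_{wa}$ of $I_w$ are at distance $\gtrsim s_w$ from one another. If $\alpha\in(0,1)$ is the dimension of the attractor, the \emph{conformal measure} is the probability measure $\sigma$ on it with $\sigma|_{I_w}=(\gamma_w)_*(|\gamma_w'|^\alpha\sigma)$ for all $w$. We write $\Ncal\ph=\ph''/\ph'$.

By a \emph{homogeneous self-similar set} we mean a set $\{\sum_{i\geq1}\omega_i\lambda^i \:|\: \omega_i\in\Sigma\}$, where $\Sigma\subset\R$ and $2\leq\#\Sigma<1/\lambda$, such that distinct words of length $n$ give partial sums at distance $\gtrsim\lambda^n$. Missing digit sets are examples. In this case we put $s_w=\lambda^n$ for words of length $n$.

\begin{df}
A \emph{nonlinear Cantor set} is a set of one of the following types.
\begin{enumerate}
\item[(I)] The attractor of a Cantor system for which there are $c,n_0>0$ such that
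\begin{equation}\label{UNI}
\inf_I|\Ncal\gamma_v-\Ncal\gamma_{v'}|\geq c
\end{equation}
whenever $v$ and $v'$ have the same length $n\geq n_0$ and different last letters.
\item[(II)] The image of a homogeneous self-similar set under a map $\Psi$ which is $C^3$ on its convex hull and satisfies $\Psi'\Psi''\neq0$ there.
\end{enumerate}
\end{df}

For instance, the numbers whose partial quotients lie in a given finite set of at least two integers form a set of type~(I). Indeed, with $\gamma_a(u)=1/(a+u)$ we have $\Ncal\gamma_v(u)=-2y/(1+uy)$, where $y=[0;a_n,\ldots,a_1]$, and~(\ref{UNI}) holds with $n_0=3$.

Each of these sets comes with a coding map $\pi$ defined on $\Sigma^\N$ and a probability measure $\mu$ on $\Sigma^\N$. This is the lift of the conformal measure in type~(I), and the uniform Bernoulli measure otherwise. For $0<\rho\leq1$, let $\Lambda_\rho$ consist of the words $w$ with $s_w\leq\rho$ that have no proper prefix with this property. The cylinders $[w]$, $w\in\Lambda_\rho$, partition $\Sigma^\N$. They satisfy $\mu([w])\asymp\rho^\kappa$, where $\kappa\in(0,1)$ is the dimension of the set, and an interval of length $\rho$ meets $O(1)$ of their images. We put $\mu_w=\pi_*(\mu|_{[w]})$.

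Now let $K=K_1\times\dots\times K_d$ be a product of such sets, all of dimension $\kappa$. We keep the letters $\pi$ and $\mu$ for the product coding map and the product measure. A \emph{cube} of generation $j\geq0$ is a product $Q=[w_1]\times\dots\times[w_d]$, with each $w_l$ in the set $\Lambda_{2^{-j}}$ of $K_l$. Two cubes are nested or disjoint. For $h\in\gauge(d\kappa)$, put
\[
h(Q)=h\bigl(\mu(Q)^{1/(d\kappa)}\bigr)\asymp h(2^{-j}).
\]
On passing to a subcube, $h(Q)$ decreases and $h(Q)/\mu(Q)$ increases. For a subset $Z$ of the coding space, $\netm^h(Z)$ denotes the infimum of $\sum_i h(Q_i)$ over all covers of $Z$ by cubes. The next definition is modelled on~\cite{F94,D08,He}.

\begin{df}
The class $\grint^h(K)$ consists of the $G_\delta$-sets $F\subseteq\R^d$ such that $\netm^h(Q\cap\pi^{-1}F)=h(Q)$ for every cube $Q$.
\end{df}

The idea that a lower bound by $\mu(Q)$ is enough for membership is due to He~\cite{He}. We include a proof in our setting. As usual, $\hau^h$ is the Hausdorff measure with gauge $h$.

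\begin{prp}\label{class}
Let $h\in\gauge(d\kappa)$.
\begin{enumerate}
\item[(a)] Let $O_n\subseteq\R^d$ be open sets and let $c_n>0$ be such that $\netm^h(Q\cap\pi^{-1}O_n)\geq c_n\mu(Q)$ for all $n\geq 1$ and all cubes $Q$. Then $\bigcap_nO_n\in\grint^h(K)$.
\item[(b)] The class $\grint^h(K)$ is closed under countable intersections.
\item[(c)] If $F\in\grint^h(K)$, then $\hau^h(F\cap K\cap V)=\infty$ for every open set $V$ meeting $K$.
\end{enumerate}
\end{prp}

\begin{proof}
(a) Suppose that cubes $Q_i$ cover $Q_*\cap\pi^{-1}\bigcap_nO_n$, with $\sum_ih(Q_i)<h(Q_*)$. Call a cube $Q$ \emph{light} if it lies in no $Q_i$ and $\sum_{Q_i\subseteq Q}h(Q_i)<h(Q)$. Thus $Q_*$ is light.

Let $Q$ be light and let $n\geq1$. By the monotonicity of $h/\mu$ we have $\sum_{Q_i\subseteq Q}\mu(Q_i)<\mu(Q)$. Hence the integrable function $\sum_i h(Q_i)\mathbf{1}_{Q_i}/\mu(Q_i)$ vanishes on a subset of $Q$ of positive measure. By martingale convergence, there is an arbitrarily small cube $Q'\subseteq Q$, lying in no $Q_i$, with $\sum_{Q_i\subseteq Q'}h(Q_i)<c_n\mu(Q')$.

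One of the maximal cubes contained in the open set $Q'\cap\pi^{-1}O_n$ must be light. Otherwise, cover this set by the $Q_i$ that contain a maximal cube, together with the remaining maximal cubes. This cover costs at most $\sum_{Q_i\subseteq Q'}h(Q_i)$, against the hypothesis. By induction we obtain nested light cubes, shrinking to a point, the $n$-th of which lies in $\pi^{-1}O_n$. That point belongs to no $Q_i$, a contradiction.

(b) This follows from (a), since $h(Q)\geq h(1)\mu(Q)$.

(c) Choose $Q$ with $\pi(Q)\subseteq V$. A cover of $F\cap\pi(Q)$ by sets of diameter less than $2^{-j}$ yields a cover of $Q\cap\pi^{-1}F$ by cubes of generation at least $j$, of comparable cost. This cost is at least the sum of $h(Q')$ over the subcubes $Q'$ of generation $j$. That sum is $\gtrsim2^{jd\kappa}h(2^{-j})\mu(Q)$, which tends to infinity.
\end{proof}

\section{Approximation by affine subspaces}\label{approx}

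We consider $K=K_1\times\dots\times K_d$, with factors of dimension $\kappa$, in either of two situations.
\begin{enumerate}
\item[(T)] The $K_l$ are nonlinear Cantor sets, and $\Phi_t(y)=y+t$ for $t\in\R^d$.
\item[(D)] The $K_l$ are homogeneous self-similar subsets of $(0,\infty)$, and $\Phi_t(y)=(t_1y_1,\ldots,t_dy_d)$ for $t\in(0,\infty)^d$.
\end{enumerate}
Let $0\leq k<d$. Let $(P_i,r_i)$ be a countable family of $k$-dimensional affine subspaces and radii in $(0,1]$. As in~\cite{D09}, we assume that for every $\eps>0$, each bounded set meets $P_i$ for only finitely many $i$ with $r_i>\eps$. Let $\Fcal$ be given by~(\ref{defF}).

\begin{thm}\label{main}
Assume \textup{(T)} or \textup{(D)}. Let $m=d-k$ and $h\in\gauge(m\kappa)$, and put
\[
g=\Id^{m(1-\kappa)}h,\qquad h_k=\Id^{k\kappa}h.
\]
\begin{enumerate}
\item[(a)] If $F\subseteq\R^d$ and $\hau^{\Id^kg}(F)=0$, then $\hau^{h_k}(F\cap\Phi_t(K))=0$ for almost every $t$.
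\item[(b)] Suppose that Lebesgue-almost every $x\in\R^d$ satisfies
\begin{equation}\label{hyp}
\dist(x,P_i)<g(r_i)^{1/m}\quad\text{for infinitely many }i.
\end{equation}
Then $\Phi_t^{-1}(\Fcal)\in\grint^{h_k}(K)$ for almost every $t$. For these $t$, we have $\hau^{h_k}(\Fcal\cap\Phi_t(K)\cap V)=\infty$ for every open set $V$ meeting $\Phi_t(K)$.
\end{enumerate}
\end{thm}

\begin{rem}
No transversality assumption is made on the $P_i$. Moreover, $\mathcal{C}\setminus\{0\}$ is a countable union of homogeneous self-similar subsets of $(0,\infty)$. So, for $d=1$, all our conclusions about Hausdorff measures hold for almost every dilate of $\mathcal{C}$ itself.
\end{rem}

\begin{rem}\label{remfail}
Part (b) is false for the translates of $\mathcal{C}$. Take the points $p3^{-j}$ with radii $3^{-vj}$, where $1<v<1/(1-\kappa)$. Then~(\ref{hyp}) holds for $h=\Id^{1/v+\kappa-1}$. Since $3^j\mathcal{C}\subseteq\mathcal{C}+\Z$, the set $\mathcal{C}+t$ can meet an interval of level $j$ only if $3^jt$ is within $3^{-(v-1)j}$ of $\Z-\mathcal{C}$. The set of such $t\in[0,1]$ has measure $O(3^{-(v-1)(1-\kappa)j})$. Hence $\Fcal\cap(\mathcal{C}+t)$ is empty for almost every $t$.
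\end{rem}

Nonlinearity enters only through the following estimate.

\begin{thm}\label{smooth}
Consider a nonlinear Cantor set of dimension $\kappa$, and let $\eps>0$. For every $q>1$ close enough to one, there is a constant $C$ such that
\[
\sum_{w\in\Lambda_\rho}\|f*\mu_w\|_q^q\leq C\,\delta^{(\kappa-\eps)(q-1)}\|f\|_q^q
\]
for all $\rho,\delta\in(0,1]$ and all $f\in L^q(\R)$ with spectrum in $\{1/(2\delta)\leq|\xi|\leq2/\delta\}$.
\end{thm}

For any $f$, Young's inequality gives the trivial bound
\begin{equation}\label{trivial}
\sum_{w\in\Lambda_\rho}\|f*\mu_w\|_q^q\lesssim\rho^{\kappa(q-1)}\|f\|_q^q.
\end{equation}
When $\rho$ is a small multiple of $\delta$, its two sides are comparable for the functions in the theorem. So $\kappa$ cannot be replaced by a larger number.

\section{Applications to Diophantine approximation}\label{dioph}

Let $\psi:\N\to(0,1]$ tend to zero, and let $g$ be as in Theorem~\ref{main}. We consider four sets $F$, each with a series $S$. In the first three cases $d=m=1$ and $k=0$.
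\begin{enumerate}
\item[(i)] $F$ is the set of $x$ with $|x-p/q|<\psi(q)$ for infinitely many reduced fractions $p/q$, and $S=\sum_q\phi(q)g(\psi(q))$, where $\phi$ is Euler's function.
\item[(ii)] $F$ is the set of $x$ with $|x-a|<\psi(H(a))$ for infinitely many real algebraic numbers $a$ of degree at most $n$, and $S=\sum_HH^ng(\psi(H))$. Here $H(a)$ is the naive height and $\psi$ is nonincreasing.
\item[(iii)] $F$ is the set of $x$ with $|x-pb^{-j}|<b^{-(v+1)j}$ for infinitely many $(p,j)\in\Z\times\N$, and $S=\sum_jb^jg(b^{-(v+1)j})$. Here $b\geq2$ is an integer and $v>0$.
\item[(iv)] $F$ is the set of $(x_1,\ldots,x_m)\in(\R^n)^m$ with $\max_l\dist(q\cdot x_l,\Z)<\|q\|\psi(\|q\|)$ for infinitely many $q\in\Z^n\setminus\{0\}$, and $S=\sum_HH^{m+n-1}g(\psi(H))$. Here $d=mn>1$ and $k=m(n-1)$.
\end{enumerate}

\begin{cor}\label{cordioph}
Assume \textup{(T)} or \textup{(D)}, and let $h\in\gauge(m\kappa)$. In each of these cases, for almost every $t$,
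\[
\left\{\begin{array}{lcl}
S=\infty&\Longrightarrow&\hau^{h_k}(F\cap\Phi_t(K))=\infty\\[1mm]
S<\infty&\Longrightarrow&\hau^{h_k}(F\cap\Phi_t(K))=0,
\end{array}\right.
\]
and $\Phi_t^{-1}(F)\in\grint^{h_k}(K)$ if and only if $S=\infty$.
\end{cor}

\begin{proof}
If $S<\infty$, the natural cover shows that $\hau^{\Id^kg}(F)=0$. If $S=\infty$, then~(\ref{hyp}) holds by a known theorem on Lebesgue measure. For (i) and (iii), this is the Duffin--Schaeffer conjecture, proved in~\cite{KM}. For (ii), it is the Khintchine-type theorem for algebraic numbers~\cite{Ber,BDV}. For (iv), it is the Khintchine--Groshev theorem without monotonicity~\cite{BV3}. In this last case $F$ contains a set~(\ref{defF}) whose radii are a constant multiple of $\psi(\|q\|)$, and constant factors do not affect the divergence of $S$. We conclude by Theorem~\ref{main} and Proposition~\ref{class}.
\end{proof}

Let $w_n^*(x)$ be Koksma's exponent, that is, the supremum of the $w$ such that $x$ lies in the set (ii) with $\psi(H)=H^{-w-1}$. Let $v_b(x)$ be the supremum of the $v$ such that $x$ lies in the set (iii). The large intersection property lets us prescribe all these exponents at once.

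\begin{cor}
Let $d=1$ and $1-\kappa<\tau<1$. For almost every $t$, each of the conditions
\[
w_n^*(x)+1=\frac{n+1}{\tau}\quad(n\geq1),\qquad v_b(x)+1=\frac1\tau\quad(b\geq2)
\]
defines a subset of $\Phi_t(K)$ of Hausdorff dimension $\tau+\kappa-1$, and so do all of them together.
\end{cor}

\begin{proof}
Take $h=\Id^{\tau+\kappa-1}$, so that $g=\Id^\tau$. At the stated exponents all the series diverge. By Proposition~\ref{class}, the intersection of the corresponding sets has infinite $\hau^h$-measure in $\Phi_t(K)$. At any larger exponent the series converges, so the points at which some exponent is larger form an $\hau^h$-null set. For the upper bounds, apply the convergence case with slightly smaller exponents and slightly larger powers of $\Id$.
\end{proof}

Thus the first term of~(\ref{BDconj}), and the formula $1/(v+1)+\kappa-1$ of~\cite[Conjecture~2]{BD} for $v_b$, are correct for almost every dilate of $\mathcal{C}$ throughout the range where they lie in $(0,\kappa)$.

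\section{Applications to dynamical systems}\label{dyn}

\subsection{Perturbation theory for Hamiltonian systems}
Let $n\geq2$ and $\nu>n-1$. Kolmogorov's construction of an invariant torus with frequency vector $\omega\in\R^n$ uses the condition $\inf_{q\in\Z^n\setminus\{0\}}\|q\|^\nu|q\cdot\omega|>0$. Let $R_{n,\nu}$ be the $G_\delta$-set on which this condition fails. We can describe it when each frequency is confined to a Cantor set.

\begin{cor}
Assume \textup{(T)} or \textup{(D)} with $d=n$. Let $h\in\gauge(\kappa)$ and $g=\Id^{1-\kappa}h$. If $\sum_HH^{n-1}g(H^{-\nu-1})$ converges, then $\hau^{h_{n-1}}(R_{n,\nu}\cap\Phi_t(K))=0$ for almost every $t$. If it diverges, then for almost every $t$ this measure is infinite and $\Phi_t^{-1}(R_{n,\nu})\in\grint^{h_{n-1}}(K)$. In particular, if $\nu+1<n/(1-\kappa)$, then for almost every $t$,
\[
\dim(R_{n,\nu}\cap\Phi_t(K))=n\kappa-1+\frac{n}{\nu+1}.
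\]
\end{cor}

\begin{proof}
In the convergence case $\hau^{\Id^{n-1}g}(R_{n,\nu})=0$ by~\cite[Theorem~9]{D09}, and Theorem~\ref{main}(a) applies. In the divergence case, note that $R_{n,\nu}$ contains the intersection over $j\geq1$ of the sets~(\ref{defF}) built on the hyperplanes $q^\perp$ with radii $\|q\|^{-\nu-1}/j$. Apply the Khintchine--Groshev theorem to $(\omega_1,\ldots,\omega_{n-1})/\omega_n$. It shows that, for almost every $\omega$ and every $c>0$, infinitely many $q$ satisfy $\dist(\omega,q^\perp)<c\,g(\|q\|^{-\nu-1})$. So each of these sets satisfies~(\ref{hyp}), and we use Theorem~\ref{main}(b) and Proposition~\ref{class}.
\end{proof}

\subsection{Rotation numbers}
For $\nu>0$, let $L_\nu$ be the set of irrationals $x$ with $\inf_{p/q}q^{\nu+2}|x-p/q|=0$. These are the rotation numbers left out by the linearization theorems for circle diffeomorphisms of Diophantine type $\nu$. The set $L_\nu$ is the intersection over $j$ of the sets (i) with $\psi(q)=q^{-\nu-2}/j$. Hence the conclusions of Corollary~\ref{cordioph} hold for $F=L_\nu$ and $S=\sum_qq\,g(q^{-\nu-2})$.

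\section{Proof of Theorem~\ref{main}}\label{proofmain}

Throughout, $t$ is restricted to a compact set $T$ of parameters.

For part (a), let $U$ be a ball of radius $r\leq 1$. Since $K$ is covered by $O(r^{-d\kappa})$ balls of radius $r$, the set of $t\in T$ for which $\Phi_t(K)$ meets $U$ has measure $O(r^{d(1-\kappa)})$. Moreover $r^{d(1-\kappa)}h_k(r)=r^kg(r)$. Cover $F$ by balls $U$ with $\sum r^kg(r)$ arbitrarily small. The sum of $h_k(r)$ over those which meet $\Phi_t(K)$ then has an arbitrarily small integral over $T$, and (a) follows.

For part (b) we first treat balls. For an open subset $U$ of the coding space, let $\netm^h_*(U)$ be the supremum of $\netm^h$ over its compact subsets. Put $R(r)=g(r)^{1/m}=r^{1-\kappa}h(r)^{1/m}$. This function is nondecreasing, and $R(r)/r$ is nonincreasing.

\begin{lem}\label{balls}
Let $K$ be a product of $m$ nonlinear Cantor sets of dimension $\kappa$, and let $h\in\gauge(m\kappa)$. There is $c>0$ with the following property. Given countably many open balls $B(x_i,r_i)$ in $\R^m$, let $O$ be their union. Let $E$ be the set of points lying in balls $B(x_i,R(r_i))$ with arbitrarily small $r_i$. Then, for almost every $t$ and every cube $Q$,
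\[
\netm^h_*\bigl(Q\cap\pi^{-1}(O-t)\bigr)\geq c\,\mu\bigl(Q\cap\pi^{-1}(E-t)\bigr).
\]
\end{lem}

\begin{proof}
Choose $\eta>0$ such that $h(r)^{1/m}/r^\eta$ is nondecreasing and $h(r)^{1/m}/r^{\kappa-\eta}$ is nonincreasing. Then $r/R(r)\lesssim r^\eta$. Put $\eps=\eta^2/4$, and take $q=1+p$ as in Theorem~\ref{smooth} for all the factors of $K$.

Let $\zeta>0$ be small. By Vitali's theorem, finitely many disjoint balls $B(x_i,R(r_i))$, with $r_i<\zeta$ and lying in a fixed bounded set, cover $E\cap(K+T)$ up to Lebesgue measure $\zeta$. We keep only these indices. For each dyadic number $r$, set
\[
\nu_r=\sum_{r/2<r_i\leq r}\Bigl(\frac{R(r_i)}{r_i}\Bigr)^m\mathbf{1}_{B(x_i,r_i)},\qquad
\tilde\nu_r=\sum_{r/2<r_i\leq r}\mathbf{1}_{B(x_i,R(r_i))}.
\]
Let $\rho=\rho(r)$ be a dyadic number with $\rho^\kappa\asymp h(r)^{1/m}r^{-2\eps}$. It tends to zero with $r$. Let $\mathcal{Q}_r$ be the set of cubes of generation $\log_2(1/\rho)$. For $Q'\in\mathcal{Q}_r$, put
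\[
a_r(Q',t)=\int_{Q'}\nu_r(t+\pi)\,\dd\mu,\qquad \tilde a_r(Q',t)=\int_{Q'}\tilde\nu_r(t+\pi)\,\dd\mu.
\]

\emph{Step 1.} We claim that, for some $c_1>0$,
\begin{equation}\label{compare}
\sum_{Q'\in\mathcal{Q}_r}\int_T|a_r(Q',t)-\tilde a_r(Q',t)|\,\dd t\lesssim r^{c_1}.
\end{equation}
Write $R=R(r)$. Apply a smooth Littlewood--Paley decomposition to $\nu_r-\tilde\nu_r$ in each coordinate. This gives pieces $f_\delta$, indexed by $m$-tuples $\delta=(\delta_l)$ of dyadic numbers in $(0,1]$. The $l$-th frequency of $f_\delta$ has size $1/\delta_l$, and $\delta_l=1$ stands for the low frequencies. Let $e_\delta$ be the contribution of $f_\delta$ to~(\ref{compare}).

The centres $x_i$ are $\gtrsim R$ apart. So the mean of $\nu_r+\tilde\nu_r$ on any rectangle with sides $\delta_l$ is $\lesssim\prod_l\max\{1,R/\max(\delta_l,r)\}$. The same bound holds for $\|f_\delta\|_\infty$, while $\|f_\delta\|_1\lesssim1$ and $\|f_\delta\|_q^q\leq\|f_\delta\|_1\|f_\delta\|_\infty^p$. After a reflection, we apply Theorem~\ref{smooth} or~(\ref{trivial}) in each coordinate in turn. We then use H\"older's inequality on $\mathcal{Q}_r\times T$, where $\#\mathcal{Q}_r\asymp\rho^{-m\kappa}$. This gives
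\[
e_\delta\lesssim\prod_{l=1}^mb(\delta_l)^{p/q},\qquad
b(u)=\min\{1,u^{\kappa-\eps}\rho^{-\kappa}\}\max\Bigl\{1,\frac{R}{\max(u,r)}\Bigr\}.
\]
Since $\rho^\kappa\asymp Rr^{\kappa-1-2\eps}$, we have
\[
b(u)\lesssim\begin{cases}
r^\eps(u/r)^{\kappa-\eps}&\text{if }u\leq r,\\
r^{\eps(1-\kappa)}&\text{if }r\leq u\leq Rr^{-\eps},\\
1&\text{if }u\geq Rr^{-\eps}.
\end{cases}
\]
Thus the tuples with $\min_l\delta_l\leq Rr^{-\eps}$ contribute a positive power of $r$ in total. There are $O(\log^m(1/r))$ other tuples. For these, we use that the two terms attached to each $i$ have the same integral, so that $e_\delta\leq\|f_\delta\|_1\lesssim R/\min_l\delta_l\leq r^\eps$. This proves~(\ref{compare}).

\emph{Step 2.} Consider the measure
\[
\theta_t=\sum_r\sum_{Q'\in\mathcal{Q}_r}\min\Bigl\{1,\frac{\tilde a_r(Q',t)}{a_r(Q',t)}\Bigr\}\,\nu_r(t+\pi)\,\mu|_{Q'},
\]
where the terms with $a_r=0$ are omitted. It is carried by $\pi^{-1}(O-t)$, and the term $(r,Q')$ has mass $\min(a_r,\tilde a_r)$. We claim that $\theta_t(Q_1)\lesssim h(Q_1)$ for every cube $Q_1$, with a constant depending only on $K$ and $h$. Let $j$ be the generation of $Q_1$, and put $s=2^{-j}$. We split the values of $r$ into three sets.

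Those with $\rho(r)\leq s$ contribute at most $\mu(Q_1)\lesssim h(s)$ in total, because $\sum_r\tilde\nu_r\leq1$.

If $R(r)\leq s<\rho(r)$, then $Q_1$ lies in a single cube of $\mathcal{Q}_r$. The contribution of $r$ is therefore
\[
\lesssim\rho^{m\kappa}\lesssim h(s)\bigl(r/R(r)\bigr)^{m\eta}r^{-2m\eps}\lesssim h(s)\,r^{m\eta^2/2},
\]
which is summable over $r$.

For the remaining values, $R(r)>s$. The corresponding balls $B(x_i,R(r_i))$ are disjoint and have radii at least $s/2$, so $O(1)$ of them meet $t+\pi(Q_1)$. Each contributes $\lesssim(R(r_i)/r_i)^m\min(s,r_i)^{m\kappa}\leq h(s)$. The claim follows.

\emph{Step 3.} Fix a cube $Q$. By Step~2 and inner regularity, $\netm^h_*(Q\cap\pi^{-1}(O-t))\geq c\,\theta_t(Q)$. For small $\zeta$, the cube $Q$ is a union of cubes of $\mathcal{Q}_r$ for each $r$ that occurs. So~(\ref{compare}) and Fubini's theorem give
\[
\theta_t(Q)\geq\mu\bigl(Q\cap\pi^{-1}(E-t)\bigr)-e(t),\qquad e\geq 0,\qquad\int_Te(t)\,\dd t\lesssim\zeta+\zeta^{c_1}.
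\]
It remains to let $\zeta$ tend to zero.
\end{proof}

We now prove (b) by slicing, as in~\cite{BV2,D09}. We have $\Fcal=\bigcap_nO_n$, where $O_n$ is the union of the open $r_i$-neighbourhoods of the $P_i$ with $r_i<1/n$. Fix $O=O_n$.

Every $k$-dimensional affine subspace is a graph over some coordinate $k$-plane, with slopes at most one. This splits the indices into finitely many classes. Fix one class and write $x=(x',x'')\in\R^m\times\R^k$, so that $P_i=\{x'=z_i(x'')\}$ in this class. Split $t$, $K$, $\pi$, $\mu$ and the cubes in the same way. Let $E$ be the set of points that satisfy~(\ref{hyp}) within this class.

For each $x''$, the slice $O_{x''}$ contains the balls $B(z_i(x''),r_i)$ with $r_i<1/n$. Every point of the slice $E_{x''}$ lies in balls $B(z_i(x''),dR(r_i))$ with arbitrarily small $r_i$. In situation (T), Lemma~\ref{balls} applied with $d^mh$ gives, for almost every $t'$ and all cubes $Q'$,
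\begin{equation}\label{slice}
\netm^h_*\bigl(Q'\cap(\Phi_{t'}\circ\pi')^{-1}O_{x''}\bigr)\gtrsim\mu'\bigl(Q'\cap(\Phi_{t'}\circ\pi')^{-1}E_{x''}\bigr).
\end{equation}

In situation (D), take logarithms in each coordinate. The dilates of $K'$ become translates of a product of sets of type~(II). For $t\in T$, only the small balls near a fixed compact subset of $(0,\infty)^m$ matter, and the change of variables is bi-Lipschitz there. Since $R(r/C)\geq R(r)/C$ for $C\geq 1$, Lemma~\ref{balls} applied with a constant multiple of $h$ again gives~(\ref{slice}).

The left side of~(\ref{slice}) is lower semicontinuous in $(t',x'')$, and the right side is Borel. By Fubini's theorem, for almost every $t$, the inequality~(\ref{slice}) holds at $x''=\Phi_{t''}(\pi''\omega'')$ for $\mu''$-almost every $\omega''$. Fix such a $t$, and let cubes $Q_l=Q_l'\times Q_l''$ cover $Q\cap(\Phi_t\circ\pi)^{-1}O$. Then
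\[
\sum_lh_k(Q_l)\gtrsim\int_{Q''}\sum_{l\,:\,\omega''\in Q_l''}h(Q_l')\,\dd\mu''(\omega'')\gtrsim\mu\bigl(Q\cap(\Phi_t\circ\pi)^{-1}E\bigr).
\]
The sets $E$ of the various classes cover almost all of $\R^d$. Hence, for almost every $t$, their preimages under $\Phi_t\circ\pi$ cover $\mu$-almost all of the coding space. We obtain $\netm^{h_k}(Q\cap\pi^{-1}\Phi_t^{-1}O_n)\gtrsim\mu(Q)$ for all $n$ and $Q$, and Proposition~\ref{class} completes the proof.

\section{Proof of Theorem~\ref{smooth}}\label{proofsmooth}

We cut the measure into smaller and smaller pieces, and we merge pieces as soon as they are translates of one another up to a fraction of the wavelength $\delta$. The point is that merging costs almost nothing in $\ell^q(L^q)$. Cancellation is produced as in the method of D.~Dolgopyat~\cite{Dol}, see also~\cite{Nau,DJ}, and~(\ref{UNI}) is a strong form of his non-integrability condition. The overall scheme is akin to decoupling arguments~\cite{Wol}.

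Fix a Cantor system $(\gamma_a)$ on $I$, of dimension $\alpha$ and with conformal measure $\sigma$. Fix $o\in I$, and put $u_w=\gamma_w(o)$ and $J(\ph)=(\ph'(o),\ph''(o))$. Let $\eps>0$ be small and let $C_0\geq1$. For a large number $A$, put
\[
\Acal=\Lambda_{1/A},\qquad\beta=A^{-\eps^2},\qquad p=(\log A)^{-2},\qquad q=1+p.
\]
Implied constants do not depend on $A$ unless this is indicated. A finite family $(\ph_j)$ in $C^2(I)$ is called \emph{regular} if
\begin{enumerate}
\item[(R1)] every difference $D=\ph_i-\ph_j$ satisfies $\sup_I(|D'|+|D''|)\leq C_0\inf_I(|D'|+|D''|)$;
\item[(R2)] every unit square contains $J(\ph_j)$ for at most $C_0\beta^{-2}$ indices $j$.
\end{enumerate}
By (R1) and bounded distortion, such a difference satisfies, for every $a\in\Acal$,
\begin{equation}\label{jets}
\sup_I(|D'|+|D''|)\lesssim A^2|J(D\circ\gamma_a)|,\qquad\sup_{I_a}|D'|\lesssim A|J(D\circ\gamma_a)|.
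\end{equation}

\subsection{A cancellation lemma}

\begin{lem}\label{cancel}
Let $(\ph_j)$ be regular, with all $J(\ph_j)$ in a square of side $A^3$. Let $p_{j,a}\asymp A^{-\alpha}$ satisfy $\sum_{a\in\Acal}p_{j,a}=1$. For $s\in[0,\beta)^2$ and $a\in\Acal$, sort the indices into groups $G$ according to the square of the grid $s+\beta\Z^2$ which contains $J(\ph_j\circ\gamma_a)$. If $A$ is large, then for all complex numbers $c_j$,
\[
\mathbb{E}_s\sum_{a\in\Acal}\sum_G\Bigl|\sum_{j\in G}p_{j,a}c_je^{\ii\ph_j(u_a)}\Bigr|^q\leq A^{-(\alpha-7\eps)p}\sum_j|c_j|^q,
\]
where $\mathbb{E}_s$ is the uniform average over $s$.
\end{lem}

\begin{proof}
By (R2) there are at most $A^7$ indices. Normalize so that $\sum_j|c_j|=1$, and regard $(j,a)$ as a random pair with law $|c_j|p_{j,a}$. Let $S_{a,G}$ be the inner sum, and put
\[
\Gamma(s)=1-\sum_{a,G}|S_{a,G}|\geq0,\qquad\Gamma=\mathbb{E}_s\Gamma(s).
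\]
Write $H$ for Shannon entropy. Our aim is to show that, for every $s$,
\begin{equation}\label{entropy}
H(j\,|\,a,G)\leq(6\eps+C\Gamma)\log A+C.
\end{equation}

Let $L=\lceil\log_2(1/\eps)\rceil$ and $r_l=A^{-1+2^{-l}}$ for $0\leq l\leq L$. Thus $r_0=1$ and $r_l^2=r_{l-1}/A$. Let $r=r_l$ and $b\in\Lambda_r$. Sort the indices into \emph{$b$-boxes} according to the position of $(\ph_j'(u_b),\ph_j''(u_b))$ in a grid of rectangles with sides $c\beta A$ and $c\beta A/r$, where $c$ is a small constant.

Let $i,j$ be in the same $b$-box, and let $D=\ph_i-\ph_j$. By (R1), $|D''|\lesssim c\beta A/r$ on $I$, and so $|D'|\lesssim c\beta A$ on $I_b$. Hence $|J(D\circ\gamma_a)|\leq\beta/4$ for every $a\in\Acal$ extending $b$. For each such $a$, the indices $i$ and $j$ are therefore in the same group for at least half of the values of $s$. Call $i$ and $j$ \emph{far} if
\[
M:=r|D'(u_b)|+r^2|D''(u_b)|>1.
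\]

\emph{Step 1: far pairs oscillate.} We claim that, for a far pair in a $b$-box and any real $\vartheta$, the mean of $1-\cos(D(u_a)+\vartheta)$ over the $a\in\Acal$ extending $b$ is $\gtrsim1$.

By (R1), $r|D'|+r^2|D''|\asymp M$ on $I_b$. Say it is at least $2c_2M$ there. Take a subcylinder $I_{b_1}$ of length $\asymp r$ on which $rD'$ varies by at most $c_2M/2$. If $r|D'|\geq c_2M$ at some point of $I_{b_1}$, then $r|D'|\gtrsim M$ on all of it. Otherwise $r^2|D''|\geq c_2M$ on $I_{b_1}$, and since its children are $\gtrsim r$ apart, $r|D'|\gtrsim M$ on one of them. In both cases $|D'|\asymp M/r$ on a subcylinder of $I_b$ of length $\asymp r$.

Cut this subcylinder into cylinders of length $\asymp r/M$ on which $D$ varies by at most one. In each of them, the values of $D$ on two different children differ by an amount between a positive constant and one. So $1-\cos(D+\vartheta)\gtrsim1$ throughout one of these children. Since $M\lesssim\beta Ar$, the children are much longer than $1/A$. Hence the selected children contain a fixed proportion of the points $u_a$ in $I_b$, which proves the claim.

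\emph{Step 2: oscillation forces cancellation.} For a $b$-box $B$, let $m(B)=\sum_{j\in B}|c_j|$. We ignore boxes with $m(B)=0$. Let $\varpi(B)$ be the sum of $|c_i||c_j|/m(B)^2$ over the far pairs in $B$. For complex numbers $z_j$, not all zero,
\[
\sum_j|z_j|-\Bigl|\sum_jz_j\Bigr|\geq\frac{1}{2\sum_j|z_j|}\sum_{i,j}|z_i||z_j|\bigl(1-\cos(\arg z_i-\arg z_j)\bigr).
\]
Split each $S_{a,G}$ along the $b$-boxes, where $b\in\Lambda_{r_l}$ is the prefix of $a$. Apply the inequality to each part $G\cap B$, and bound its denominator by $CA^{-\alpha}m(B)$. Average over $s$, sum over $a$ and use Step~1. For each $l$, this yields
\begin{equation}\label{gain}
\sum_{a\in\Acal}A^{-\alpha}\sum_Bm(B)\varpi(B)\lesssim\Gamma.
\end{equation}

\emph{Step 3: proof of~(\ref{entropy}).} Let $X_l$ be the $b$-box of $j$, where $b$ is the prefix of $a$ in $\Lambda_{r_l}$, and let $X_{-1}=j$. Then
\[
H(j\,|\,a,G)\leq H(X_L\,|\,a,G)+\sum_{l=0}^LH(X_{l-1}\,|\,a,X_l).
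\]
By~(\ref{jets}), differences within a group satisfy $|D''|\lesssim\beta A^2$ on $I$ and $|D'(u_a)|\lesssim\beta A$. Thus $|D'(u_b)|\lesssim\beta A^2r_L$ for the prefix $b\in\Lambda_{r_L}$. A group therefore meets $O((Ar_L)^2)$ boxes, and the first term is at most $2\eps\log A+C$.

Now condition on $a$ and on $X_l=B$. There is $i\in B$ such that $j$ is far from $i$ with conditional probability $O(\varpi(B))$. If $j$ is not far from $i$, then $X_{l-1}$ takes $O(\beta^{-2})$ values. For $l=0$ this is (R2). For $l\geq1$, condition (R1) gives $|D''|\lesssim r_l^{-2}=A/r_{l-1}$ on $I$. Hence $|D'|\lesssim A$ within distance $O(r_{l-1})$ of $u_b$, which leaves $O(\beta^{-2})$ boxes at level $l-1$. It follows that
\[
H(X_{l-1}\,|\,a,X_l=B)\leq2\eps^2\log A+C\varpi(B)\log A+C.
\]
We average, use~(\ref{gain}), and sum over $l$. As $L+1\leq2/\eps$, we obtain~(\ref{entropy}).

\emph{Step 4: conclusion.} Let $m_{a,G}\geq|S_{a,G}|$ be the probability of $(a,G)$, and put $\ell_{a,G}=\log(1/m_{a,G})$. Then
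\[
|S_{a,G}|^q\leq|S_{a,G}|(1-p\ell_{a,G}+p^2\ell_{a,G}^2).
\]
There are at most $A^9$ pairs $(a,G)$. Treating separately those with $m_{a,G}<A^{-10}$, we find
\[
\sum_{a,G}|S_{a,G}|\ell_{a,G}\geq H(a,G)-10\Gamma(s)\log A-1,\qquad\sum_{a,G}m_{a,G}\ell_{a,G}^2\lesssim\log^2A=\frac1p.
\]
Moreover $H(a,G)=H(j,a)-H(j\,|\,a,G)$ and $H(j,a)\geq H(j)+\alpha\log A-C$. With~(\ref{entropy}), this gives
\[
\mathbb{E}_s\sum_{a,G}|S_{a,G}|^q\leq1-(1-Cp\log A)\Gamma-pH(j)-(\alpha-6\eps)p\log A+Cp.
\]
Since $p\log A\to0$, for large $A$ the right side is at most
\[
1-pH(j)-(\alpha-7\eps)p\log A\leq A^{-(\alpha-7\eps)p}e^{-pH(j)}.
\]
Finally, $e^{-pH(j)}\leq\sum_j|c_j|^q$ by Jensen's inequality.
\end{proof}

\subsection{Merging pieces}

By a smooth partition of the spectrum into $O_A(1)$ parts, and complex conjugation, we may assume that $f$ has spectrum in $[\xi(1-A^{-4}),\xi(1+A^{-4})]$, where $\xi\asymp1/\delta$. By~(\ref{trivial}), we may also assume that $\xi$ is large in terms of $A$. Write $T_yF=F(\cdot-y)$. For any $F\in L^q$ with such a spectrum, Bernstein's inequality gives
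\begin{equation}\label{bern}
\|T_yF-F\|_q\lesssim\xi|y|\|F\|_q,\qquad\|T_yF-e^{-\ii\xi y}F\|_q\lesssim A^{-4}\xi|y|\|F\|_q.
\end{equation}

We work with $C^2$ maps $\ph:I\to\R$ such that $\ph'\neq0$ and $|\Ncal\ph|\lesssim1$. To each of them we attach a probability density $\varrho_\ph$ with respect to $\sigma$. In type~(I) it is proportional to $|\ph'|^\alpha$. In type~(II) the system $(\gamma_a)$ will be affine, and we take $\varrho_\ph=1$. Put
\[
\sigma_\ph=\ph_*(\varrho_\ph\sigma),\qquad p_{\ph,a}=\int_{I_a}\varrho_\ph\,\dd\sigma\asymp A^{-\alpha}\quad(a\in\Acal).
\]
In both types,
\begin{equation}\label{split}
p_{\ph,a}\,\varrho_{\ph\circ\gamma_a}=(\varrho_\ph\circ\gamma_a)\,|\gamma_a'|^\alpha,\qquad\sigma_\ph=\sum_{a\in\Acal}p_{\ph,a}\sigma_{\ph\circ\gamma_a}.
\end{equation}

A \emph{packet} $P$ is a finite positive measure $\mathbf{m}$ on such maps, together with one such map $\chi$, its \emph{representative}. It stands for the measure $\sigma_P=\int\sigma_\ph\,\dd\mathbf{m}(\ph)$. Define $U_P:I\to L^q$ and the \emph{size} of $P$ by
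\[
U_P(u)=\int\frac{\varrho_\ph(u)}{\varrho_\chi(u)}\,T_{\ph(u)-\chi(u)}f\,\dd\mathbf{m}(\ph),\qquad N(P)=\|U_P(o)\|_q+\beta^{-1/2}\operatorname{Lip}(U_P).
\]
Since $f*\sigma_P=\int T_{\chi(u)}U_P(u)\varrho_\chi(u)\,\dd\sigma(u)$, we have
\begin{equation}\label{size}
\|f*\sigma_P\|_q\leq\sup_u\|U_P(u)\|_q\leq N(P).
\end{equation}

A \emph{pool} is a finite family of packets $P_j=(\mathbf{m}_j,\chi_j)$ such that $(-\xi\chi_j)$ is regular. We \emph{refine} a pool as follows. First divide it into \emph{blocks}, according to the position of $J(-\xi\chi_j)$ in a grid of mesh $A^3$. In each block choose a shift $s$, and form the groups of Lemma~\ref{cancel} for the functions $-\xi\chi_j$. Each pair $(a,G)$ gives a new packet. It consists of the maps $\ph\circ\gamma_a$, weighted by $p_{\ph,a}\sum_{j\in G}\dd\mathbf{m}_j(\ph)$, and its representative is $\chi_{i}\circ\gamma_a$ for some $i\in G$. By~(\ref{split}), refinement preserves the sum of the measures $\sigma_P$.

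\begin{lem}\label{step}
Suppose that $\xi|\chi_j'|\geq A^3$ for all $j$. If $A$ is large, the shifts can be chosen so that the new packets satisfy $\sum_PN(P)^q\leq A^{-(\alpha-8\eps)p}\sum_jN(P_j)^q$.
\end{lem}

\begin{proof}
It is enough to treat one block. Write $U_j$, $N_j$ and $p_{j,a}$ for $U_{P_j}$, $N(P_j)$ and $p_{\chi_j,a}$. Let $P$ be the packet attached to $(a,G)$, and let $\chi$ be its representative. By~(\ref{split}),
\[
U_P(u)=\sum_{j\in G}p_{j,a}V_j(u)\,T_{E_j(u)}U_j(\gamma_a(u)),\qquad V_j=\frac{\varrho_{\chi_j\circ\gamma_a}}{\varrho_\chi},\quad E_j=\chi_j\circ\gamma_a-\chi.
\]
By~(\ref{jets}), $\xi(|E_j'|+|E_j''|)\lesssim\beta$ on $I$. We also have the identity
\begin{equation}\label{ident}
(\ph-\chi)''=\Ncal\ph\cdot(\ph-\chi)'+\chi'\cdot(\Ncal\ph-\Ncal\chi).
\end{equation}
As $\xi|\chi'|\geq1$, it shows that $|(\log V_j)'|\lesssim\beta$. Being a ratio of continuous probability densities, $V_j$ takes the value one. Hence $|V_j-1|+|V_j'|\lesssim\beta$. By~(\ref{bern}),
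\[
\operatorname{Lip}(U_P)\lesssim(\beta+A^{-1})\sum_{j\in G}p_{j,a}N_j.
\]

Next we estimate $U_P(o)$. Replacing $V_j(o)$ by one and $U_j(u_a)$ by $U_j(o)$ costs $O(\beta^{1/2}\sum_{j\in G}p_{j,a}N_j)$. Fix a representative $\chi_*$ in the block, and write
\[
\chi_j(u_a)=\chi_j(o)+\bigl(\chi_*(u_a)-\chi_*(o)\bigr)+y_{j,a}.
\]
Then $\xi|y_{j,a}|\lesssim A^3$ by (R1). By~(\ref{bern}), the translation by $y_{j,a}$ may be replaced by the factor $e^{-\ii\xi y_{j,a}}$, with relative error $O(1/A)$. Translations and unimodular factors common to all $j\in G$ do not change the norm. Therefore, with $F_j=e^{\ii\xi\chi_j(o)}T_{\chi_j(o)}U_j(o)$,
\begin{equation}\label{NP}
N(P)\leq\Bigl\|\sum_{j\in G}p_{j,a}e^{-\ii\xi\chi_j(u_a)}F_j\Bigr\|_q+C\beta^{1/2}\sum_{j\in G}p_{j,a}N_j.
\end{equation}

The functions $F_j$ depend neither on $a$ nor on $s$. Apply Lemma~\ref{cancel} with $c_j=F_j(x)$ and integrate in $x$. For some $s$, the first terms in~(\ref{NP}) have $\ell^q$ norm at most $A^{-(\alpha-7\eps)p/q}\|(N_j)\|_{\ell^q}$. A block has at most $A^7$ members and $A^{7p}=O(1)$. So, by H\"older's inequality, the second terms have $\ell^q$ norm $O(\beta^{1/2})\|(N_j)\|_{\ell^q}$. This error is absorbed, since $\beta^{1/2}=o(p\log A)$.
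\end{proof}

\subsection{End of the proof}

We describe the initial pools and the rule which sorts new packets into pools. In both types, (R1) will hold for any two maps that can occur in one pool, with a fixed constant.

To check (R2) after a refinement, it is enough to show that the new packets of a pool whose jets $J(\xi\chi)$ lie in a given unit square involve $O(1)$ words $a\in\Acal$. Indeed, under the rules below, $a$ determines the parent pool. By~(\ref{jets}), $O(1)$ of its blocks are involved. Each block supplies $O(\beta^{-2})$ such packets. In particular, $C_0$ does not grow from one step to the next.

\emph{Type \textup{(I)}.} We use the given system, so that $\alpha=\kappa$. Splitting each cylinder into $O(1)$ parts, we may assume that the words of $\Lambda_\rho$ have length at least $n_0$. Fix $w\in\Lambda_\rho$, and start from the packet made of the single map $\gamma_w$ with weight one. Its size is $\|f\|_q$, and $\mu_w=\mu([w])\sigma_{\gamma_w}$. After each step, we put in one pool all the packets whose words have the same length.

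Two distinct words in a pool can be written $vz$ and $v'z$, with $v$ and $v'$ as in~(\ref{UNI}). Then
\begin{equation}\label{shape}
|\Ncal\gamma_{vz}-\Ncal\gamma_{v'z}|=|(\Ncal\gamma_v-\Ncal\gamma_{v'})\circ\gamma_z|\,|\gamma_z'|\asymp s_z\quad\text{on }I.
\end{equation}
So the last term of~(\ref{ident}) has constant order of magnitude on $I$. Since $\Ncal\gamma_{vz}$ is bounded, Gronwall's lemma gives (R1).

For (R2), take two new representatives whose jets lie in one unit square, and let $a$ and $a'$ be the words of $\Acal$ just appended to them. If the representatives are distinct, then~(\ref{ident}) and~(\ref{shape}) give $s_z\lesssim1/(\xi s_{v'z})\lesssim A^{-2}$. As $s_{a'}\asymp1/A$, the word $a'$ is then a suffix of $z$. In any case, $a'$ is a suffix of the word of the first representative. A given word has $O(1)$ suffixes in $\Acal$, and (R2) follows.

\emph{Type \textup{(II)}.} By~(\ref{trivial}), we may assume that $\rho\geq\xi^{-1+3\eps}$. Fix a large integer $M\geq1/\eps$. Write $\sum_i\omega_i\lambda^i=y+u$, where $u$ collects the terms with $M\mid i$. Then $y$ and $u$ are independent under $\mu$. The law of $u$ is the conformal measure $\sigma$ of the Cantor system $\gamma_a(u)=\lambda^M(a+u)$, $a\in\Sigma$, acting on the convex hull of its attractor. Its dimension is $\alpha=\kappa/M\leq\eps$. The Cantor measure is the average over $y$ of the measures $\sigma_{\Psi(y+\cdot)}$.

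Form the initial packets by fixing the digits of $y$ down to the scale $1/\xi$, the weights being given by the law of $y$. Choose the representatives by giving all the remaining digits of $y$ one fixed value. Each packet has mass $\asymp\xi^{-(\kappa-\alpha)}$. By~(\ref{bern}), its size is at most $O_A(\|f\|_q)$ times its mass. Hence
\begin{equation}\label{init}
\sum_PN(P)^q\lesssim_A\xi^{-(\kappa-\eps)p}\|f\|_q^q.
\end{equation}

Let $\ell$ be the length of the words in $\Lambda_\rho$. Two packets belong to the same pool if their digits of $y$ agree up to rank $\ell$ and the same word $b$ has been appended to them so far. The difference $D$ of two maps $\Psi(y+\gamma_b)$ and $\Psi(y'+\gamma_b)$ satisfies $|D'|\asymp s_b|y-y'|$ and $|D''|\lesssim s_b^2|y-y'|$. This gives (R1). It also gives (R2) for the initial pools, whose representatives are $\gtrsim1/\xi$ apart in $y$. At the later steps, each pool involves a single word $a$, so (R2) holds too.

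\emph{Iteration.} Put $\rho_0=\rho$ in type~(I) and $\rho_0=1$ in type~(II). After $n$ steps, all the representatives satisfy
\[
C^{-1}\rho_0(CA)^{-n}\leq|\chi'|\leq C\rho_0(C/A)^n.
\]
Take $A$ so large that $C\leq A^\eps$. Let $n\geq0$ be the least integer with $\xi\rho_0(CA)^{-n}<CA^3$. Then Lemma~\ref{step} can be applied $n$ times. Moreover,
\[
A^n\lesssim_A\xi,\qquad C^n\lesssim_A\xi^\eps,\qquad A^{-n}\lesssim_A\xi^{\eps-1}\rho_0^{-1}.
\]
The final jets $J(\xi\chi)$ are thus $O_A(\xi^{2\eps})$. By (R2), each final pool has $O_A(\xi^{4\eps})$ packets.

In type~(I) there are $O_A(n+1)=O_A(\xi^\eps)$ final pools. By~(\ref{size}) and H\"older's inequality,
\[
\|f*\sigma_{\gamma_w}\|_q^q\lesssim_A\xi^{5\eps p}A^{-(\kappa-8\eps)pn}\|f\|_q^q\lesssim_A\xi^{-(\kappa-14\eps)p}\rho^{-\kappa p}\|f\|_q^q.
\]
We multiply by $\mu([w])^q$ and sum over $w$, using $\sum_w\mu([w])^q\lesssim\rho^{\kappa p}$.

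In type~(II) the final words $b$ satisfy $s_b\lesssim_A\xi^{2\eps-1}$, so they fix all the digits of $u$ up to rank $\ell$. Each $\mu_w$ is therefore the sum of the measures $\sigma_P$ over some of the final pools, and each pool is used for one $w$ only. A given $w$ uses at most $(\#\Acal)^n\lesssim_A\xi^{2\eps}$ pools. By~(\ref{size}), H\"older's inequality and~(\ref{init}),
\[
\sum_w\|f*\mu_w\|_q^q\lesssim_A\xi^{6\eps p}A^{8\eps pn}\xi^{-(\kappa-\eps)p}\|f\|_q^q\lesssim_A\xi^{-(\kappa-15\eps)p}\|f\|_q^q.
\]

In both types the estimate holds for every large $A$, that is, for every $q$ close enough to one. Replacing $\eps$ by $\eps/15$ gives Theorem~\ref{smooth}.

\end{document}
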